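\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\fu}{\mathfrak u}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
\title{Spectral gap and rigidity for the II$_1$ factors of $\PSL_n(\Z)$}
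\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all sufficiently large $n$, we show that the II$_1$ factor $L(\PSL_n(\Z))$ is not stably isomorphic to $L(\PSL_3(\Z))$, has trivial fundamental group, and is prime. We use spectral gap in matrix ultraproducts to recover from this factor the growth of the finite dimensional representations of the group, and we show that this growth has exponent less than $1$.
\end{abstract}

\maketitle

\section{Introduction}
Kazhdan introduced \emph{property (T)} to study lattices in simple Lie groups of higher rank, the basic examples being $\PSL_n(\Z)$, $n\ge3$ (\cite{Ka67}). Connes showed that the II$_1$ factor of an ICC property (T) group has countable fundamental group (\cite{Co80a}), and conjectured that such a factor determines the group (\cite{Co80b}). This leads to three test questions about the factors $L(\PSL_n(\Z))$: whether they depend on $n$, whether their fundamental groups are trivial, and whether they are prime. Such questions have been answered for other property (T) groups. Lattices in $\mathrm{Sp}(n,1)$ give factors which remember $n$ (\cite{CH89}) and are prime (\cite{Oz04}). Property (T) factors with trivial fundamental group were found in \cite{CDHK24}, and W$^*$-superrigid property (T) groups in \cite{CIOS23}. Property (T) alone does not force the fundamental group to be trivial (\cite{Su26}). To our knowledge, none of the three questions had been answered for any of the groups $\PSL_n(\Z)$, $n\ge3$.

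Our approach is through \emph{spectral gap} for inclusions of von Neumann algebras (\cite{Po12}). Tan proved that a II$_1$ factor $M$ has property (T) exactly when $M'\cap\tilde M^\omega=(M'\cap\tilde M)^\omega$ for every tracial extension $\tilde M$ (\cite{Ta22}). Alekseev, Liu and Thom recently obtained a counterpart for matrix ultraproducts: the relative commutant of a property (T) factor is an ultraproduct of subalgebras, although the factor does not embed into the individual matrix algebras (\cite{ALT26}). Embeddings of property (T) factors into ultraproducts are also studied in \cite{Pe26}. We use these embeddings to answer the three questions for large $n$. Throughout, $n_0$ denotes a sufficiently large absolute constant.

\begin{theorem}\label{noniso}
If $n\ge n_0$, then $L(\PSL_n(\Z))$ is not isomorphic to $L(\PSL_3(\Z))^t$ for any $t>0$.
\end{theorem}

\begin{theorem}\label{prime}
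If $n\ge n_0$, then $L(\PSL_n(\Z))$ has trivial fundamental group and is prime.
\end{theorem}

The idea is to count. The embeddings of a factor into matrix ultraproducts with trivial relative commutant depend only on the factor. Large irreducible representations of $\PSL_n(\Z)$ give such embeddings, by a theorem of Bekka (\cite{Be07}). Our first tool says that there are no others (see Section \ref{ultra} for the terminology).

\begin{theorem}\label{lifting}
Let $n\ge n_0$ and let $\pi:\PSL_n(\Z)\to\U(\prod_\omega\M_{d_k})$ be an irreducible homomorphism. Then there are irreducible unitary representations $\sigma_k$ of $\PSL_n(\Z)$ with $\lim_\omega\dim\sigma_k/d_k=1$ and $\pi(g)=(\sigma_k(g))_k$ for all $g$.
\end{theorem}

This is a form of flexible Hilbert--Schmidt stability in the sense of \cite{BL20}. Besides \cite{ALT26}, the proof uses the self-correction method of Blum, Luby and Rubinfeld (\cite{BLR93}). The independence of random variables needed in that method is replaced by an estimate which follows from Kassabov's Kazhdan constants (\cite{Ka05}). The last step is the averaging argument of Gowers and Hatami (\cite{GH17}).

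Theorem \ref{lifting} makes the number of irreducible representations of dimension at most $D$ an asymptotic invariant of the factor. This already shows that the fundamental group is trivial. For Theorem \ref{noniso} we must compare the numbers for different $n$. Let $\zeta_G(s)=\sum_\sigma(\dim\sigma)^{-s}$, where $\sigma$ runs over the finite dimensional irreducible unitary representations of $G$. The abscissa of convergence for $\SL_3(\Z)$ is $1$ (\cite{AKOV13}). For general $n\ge3$ it is known to lie between $1/15$ (\cite{LL08}) and $2$ (\cite{Bu21}, building on \cite{AA18}). These bounds do not separate the two cases, so we prove the following.

\begin{theorem}\label{growth}
If $n\ge n_0$, then $\zeta_{\SL_n(\Z)}(19/20)<\infty$.
\end{theorem}

{\it Organization of the paper.} Section \ref{prelim} collects notation and the results we quote. In Section \ref{factors} we prove Theorems \ref{noniso} and \ref{prime} assuming Theorems \ref{lifting} and \ref{growth}, which are proved in Sections \ref{approx} and \ref{count} respectively.

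\section{Preliminaries}\label{prelim}
We write $\M_d$ for the complex $d\times d$ matrices, $\tr$ and $\|\cdot\|_2$ for the normalized trace and its norm, and $\Tr$ and $\|\cdot\|_{\HS}$ for the unnormalized ones. See \cite{AP18} for II$_1$ factors and \cite{BdlHV08} for property (T) groups.

\subsection{Matrix Ultraproducts}\label{ultra}
Let $\omega$ be a non-principal ultrafilter on a countable set. Limits in $k$ and the words ``almost all $k$'' refer to $\omega$. Let $Q=\prod_\omega\M_{d_k}$ be the tracial ultraproduct. If $d_k'/d_k\to1$, we identify $Q$ with $\prod_\omega\M_{d'_k}$ by adding or removing corners of negligible trace. A homomorphism $\pi$ into $Q$, from a group or from an algebra, is \emph{irreducible} if its range has trivial relative commutant.

A subalgebra of $Q$ is \emph{internal} if it equals $\prod_\omega B_k$ for unital $*$-subalgebras $B_k\subset\M_{d_k}$. Averaging over $\U(B_k)$ shows that its relative commutant is then $\prod_\omega B_k'$ and its center is $\prod_\omega\mathcal Z(B_k)$.

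If $X=\prod_\omega X_k$ is an ultraproduct of finite sets, a map $\rho:X\to\U(Q)$ is \emph{internal} if $\rho((x_k)_k)=(\rho_k(x_k))_k$ for some maps $\rho_k:X_k\to\U(\M_{d_k})$. An identity between internal maps holds on $X$ if and only if it holds for the $\rho_k$ up to an error which tends to $0$ \emph{uniformly} in the variables. To see this, choose the worst values of the variables for each $k$. We use this principle without further comment.

\subsection{Property (T) and Spectral Gap}\label{gap}
If $G$ has property (T) and $S$ is a finite generating set, there is $\kappa>0$ such that in every unitary representation
\begin{equation}\label{kazhdan}
\|\xi-E\xi\|^2\le\kappa\sum_{s\in S}\|s\xi-\xi\|^2,
\end{equation}
where $E$ is the projection onto the invariant vectors. The groups $\SL_N(\Z)$ and $\Z^N\rtimes\SL_N(\Z)$ have property (T) for $N\ge3$. By \cite[Theorem A]{Ka05}, there is an absolute constant $C$ such that for $\SL_N(\Z)$
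\begin{equation}\label{kassabov}
\|\xi-E\xi\|\le C\sqrt N\max_{i\ne j}\|e_{ij}\xi-\xi\|,
\end{equation}
where $e_{ij}(r)$ denotes an elementary matrix and $e_{ij}=e_{ij}(1)$. If $F\subset\SL_2(\Z)$ has finite index, then $(\Z^2\rtimes F,\Z^2)$ has relative property (T) (\cite{Bu91}). So almost invariant vectors for $\Z^2\rtimes F$ are uniformly almost invariant under $\Z^2$.

If $M$ is a II$_1$ factor with property (T), then \eqref{kazhdan} holds for some finite set $S\subset\U(M)$ acting by conjugation on any $M$-$M$-bimodule, with $E$ the projection onto the central vectors. Moreover, unital trace preserving completely positive maps on $M$ which converge to the identity pointwise in $\|\cdot\|_2$ converge uniformly on the unit ball (\cite{CJ85}, \cite[Chapter 14]{AP18}). A tensor factor of $M$ also has property (T).

\begin{theorem}[{\cite[Theorem B]{ALT26}}]\label{ALT}
Let $S\subset\U(Q)$ be a finite set whose conjugation action on $L^2(Q)$ has spectral gap on the orthogonal complement of $S'\cap Q$. Then $S'\cap Q$ is internal.
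\end{theorem}

In particular, the relative commutant of the image in $Q$ of a property (T) group or factor is internal.

\subsection{Representations of \texorpdfstring{$\PSL_m(\Z)$}{PSL(m,Z)}}
Let $\Irr(G)$ be the set of classes of finite dimensional irreducible unitary representations of $G$, continuous ones if $G$ is profinite. For $m\ge3$, every element of $\Irr(\SL_m(\Z))$ factors through some $\SL_m(\Z/q)$ (\cite{BMS67}, see also \cite{Be07}). Therefore
\begin{equation}\label{euler}
\zeta_{\PSL_m(\Z)}(s)\le\zeta_{\SL_m(\Z)}(s)=\prod_p\zeta_{\SL_m(\Z_p)}(s).
\end{equation}
Bekka proved that a representation of $\PSL_m(\Z)$ which generates a II$_1$ factor extends to an isomorphism from $L(\PSL_m(\Z))$ onto that factor (\cite{Be07}).

\begin{lemma}\label{reps}
Let $\Lambda=\PSL_m(\Z)$, $m\ge3$.
\begin{enumerate}
\item If $\sigma_k,\sigma'_k\in\Irr(\Lambda)$ and there are $T_k\ne0$ with $\|\sigma_k(g)T_k-T_k\sigma'_k(g)\|_{\HS}=o(\|T_k\|_{\HS})$ for all $g$, then $\sigma_k\cong\sigma'_k$ for almost all $k$. In particular, $\Irr(\Lambda)$ has finitely many elements of each dimension.
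\item If $\sigma_k\in\Irr(\Lambda)$ and $d_k=\dim\sigma_k\to\infty$, then $\sigma=(\sigma_k)_k$ extends to an irreducible embedding $L(\Lambda)\to\prod_\omega\M_{d_k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{kazhdan}, almost every $\sigma_k\otimes\overline{\sigma_k'}$ has an invariant vector. This gives (1), the last assertion following by compactness. In (2), Schur's lemma and \eqref{kazhdan} show that $\sigma$ is irreducible. So $\sigma(\Lambda)''$ is an irreducible subfactor of a II$_1$ factor. It is therefore of type II$_1$, and Bekka's theorem applies.
\end{proof}

\subsection{The Orbit Method}\label{orbit}
We identify $\mathbb Q_p/\Z_p$ with the $p$-power roots of unity, and write $\hat\fu$ for the dual of a $\Z_p$-lattice $\fu$. We use two forms of Kirillov's orbit method.

(a) Let $p$ be any prime. For $l$ large and $\mathfrak h=p^l\mathfrak{sl}_n(\Z_p)$, the elements of $\Irr(\exp\mathfrak h)$ are in bijection with the $\exp\mathfrak h$-orbits $\Omega\subset\hat{\mathfrak h}$. The representation attached to $\Omega$ has dimension $|\Omega|^{1/2}$ (\cite{Ho77}, \cite{JZ06}).

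(b) Let $p>n^2$, let $\cO$ be a unital subring with $pM_n(\Z_p)\subset\cO\subset M_n(\Z_p)$, and let $\fu$ be its Jacobson radical. Then $\fu^n\subset pM_n(\Z_p)\subset\fu$, so $\exp$ maps $\fu$ bijectively onto $U=1+\fu$. This is a torsion free $p$-adic analytic pro-$p$ group of dimension less than $p$. By \cite{GS09}, the elements of $\Irr(U)$ are in bijection with the $U$-orbits $\Omega\subset\hat\fu$, and their characters are $\exp x\mapsto|\Omega|^{-1/2}\sum_{f\in\Omega}f(x)$.

\section{Property (T) and the factors of \texorpdfstring{$\PSL_n(\Z)$}{PSL(n,Z)}}\label{factors}
In this section we prove Theorems \ref{noniso} and \ref{prime}, assuming Theorems \ref{lifting} and \ref{growth}. Let $\Gamma=\PSL_n(\Z)$ with $n\ge n_0$. We first turn an isomorphism of factors into a map between representations.

\begin{proposition}\label{transfer}
Let $\Lambda=\PSL_m(\Z)$ with $m\ge3$, and suppose $L(\Gamma)\cong L(\Lambda)^t$. Then there is a map $F:\Irr(\Lambda)\to\Irr(\Gamma)$, injective outside a finite set, such that $\dim F(\sigma)/\dim\sigma\to t$ as $\dim\sigma\to\infty$.
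\end{proposition}
\begin{proof}
Let $N=\M_r\otimes L(\Lambda)$ and let $\theta:L(\Gamma)\to pNp$ be an isomorphism, where $(\Tr\otimes\tau)(p)=t$. We write $\sigma$ also for $\mathrm{id}_{\M_r}\otimes\sigma$.

Every $x\in N$ has a bounded family of representatives $x_\sigma\in\M_r\otimes\mathrm{End}(\sigma)$, $\sigma\in\Irr(\Lambda)$, in the following sense: for every sequence $(\sigma_k)$ as in Lemma \ref{reps}(2), the image of $x$ under the associated embedding is $(x_{\sigma_k})_k$. Indeed, by Kaplansky's theorem there are $y_j\in\M_r\otimes\C\Lambda$, bounded in the full C$^*$-norm, with $\|y_j-x\|_2<2^{-j}$. By Lemma \ref{reps}(2), $\|\sigma(y)\|_2\to\|y\|_2$ as $\dim\sigma\to\infty$, for every $y\in\M_r\otimes\C\Lambda$. Choose $D_j\nearrow\infty$ such that $\|\sigma(y_j-y_i)\|_2<2^{1-i}$ whenever $i\le j$ and $\dim\sigma\ge D_j$. Then put $x_\sigma=\sigma(y_j)$ for $D_j\le\dim\sigma<D_{j+1}$.

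Let $S$ be a finite generating set of $\Gamma$. By functional calculus, we may represent $p$ by projections $p_\sigma$, and $\theta(u_s)$, $s\in S$, by unitaries $w_\sigma(s)$ on the range of $p_\sigma$. For $\rho\in\Irr(\Gamma)$ let
\[
e(\sigma,\rho)=(\dim\sigma)^{-1/2}\inf_T\Big(\|T^*T-1\|_{\HS}+\|TT^*-1\|_{\HS}+\sum_{s\in S}\|Tw_\sigma(s)-\rho(s)T\|_{\HS}\Big),
\]
where $T$ runs over the contractions from the range of $p_\sigma$ to the space of $\rho$. A corner of an irreducible inclusion of factors is irreducible. So along any sequence with $\dim\sigma_k\to\infty$, the $w_{\sigma_k}$ define an irreducible homomorphism of $\Gamma$. Theorem \ref{lifting} now shows that $\inf_\rho e(\sigma,\rho)\to0$ as $\dim\sigma\to\infty$. Choose $F(\sigma)$ with $e(\sigma,F(\sigma))\to0$. Since $\Tr(T^*T)=\Tr(TT^*)$, we get $\dim F(\sigma)/\dim\sigma\to t$.

Suppose that $F(\sigma_k)=F(\sigma_k')$, where $\sigma_k\not\cong\sigma_k'$ and both dimensions tend to infinity. The ratio of these dimensions tends to $1$, so we get two embeddings $\sigma,\sigma':N\to\M_r\otimes Q$ into the same algebra. Composing the operators $T$ gives $v\in\M_r\otimes Q$ with $vv^*=\sigma(p)$, $v^*v=\sigma'(p)$ and $\sigma(x)v=v\sigma'(x)$ for $x\in pNp$. Choose finitely many partial isometries $z_i\in N$ with $z_i^*z_i\le p$ and $\sum_iz_iz_i^*=1$. Then $\sum_i\sigma(z_i)v\sigma'(z_i)^*$ is a unitary which intertwines $\sigma$ and $\sigma'$ on $N$. It commutes with $\M_r$, so it lies in $Q$. This contradicts Lemma \ref{reps}(1).
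\end{proof}

\begin{proof}[Proof of Theorem \ref{noniso}]
Suppose $L(\Gamma)\cong L(\Lambda)^t$, where $\Lambda=\PSL_3(\Z)=\SL_3(\Z)$. By Proposition \ref{transfer} and Theorem \ref{growth}, $\zeta_\Lambda(19/20)<\infty$.

On the other hand, $\Lambda$ has $p$ orbits on pairs of non-zero vectors of $\F_p^3$. So the commutant of its representation on $\ell^2(\F_p^3\setminus\{0\})$ has dimension $p$. This representation is the sum of the $p-1$ spaces of $\chi$-homogeneous functions, where $\chi$ is a character of $\F_p^\times$, and the space with $\chi=1$ is reducible. Hence the other $p-2$ spaces are irreducible and pairwise inequivalent. They have dimension $p^2+p+1$, so
\[
\zeta_\Lambda(1)\ge\sum_p\frac{p-2}{p^2+p+1}=\infty,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}]
Let $M=L(\Gamma)$. If its fundamental group is not trivial, then $M\cong M^t$ for some $t<1$. Fix $t<t'<1$, and let $R(D)$ be the number of $\sigma\in\Irr(\Gamma)$ with $\dim\sigma\le D$. By Proposition \ref{transfer}, $R(D)\le R(t'D)+C$ for some constant $C$ and all $D$. So $R(D)=O(\log D)$, and $\zeta_\Gamma(s)<\infty$ for every $s>0$. But the doubly transitive action on $\mathbb P^{n-1}(\F_p)$ gives an irreducible representation of dimension $p+\dots+p^{n-1}$ for each prime $p$. Hence $\zeta_\Gamma(1/(n-1))=\infty$, a contradiction.

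Now suppose $M=M_1\overline\otimes M_2$ with $M_1,M_2$ of type II$_1$. Choose $\sigma_k\in\Irr(\Gamma)$ with $\dim\sigma_k\to\infty$, and let $\sigma:M\to Q$ be the associated embedding. Since $M_1$ has property (T), Theorem \ref{ALT} gives $\sigma(M_1)'\cap Q=\prod_\omega B_k$. This algebra contains $\sigma(M_2)$, so its center commutes with $\sigma(M)$ and is trivial. Thus $B_k$ has a minimal central projection whose trace tends to $1$. Cutting by it, we get
\[
Q=\prod_\omega\M_{a_k}\otimes\M_{b_k},\qquad\sigma(M_1)\subset\prod_\omega\M_{a_k}\otimes1,\qquad\sigma(M_2)\subset\prod_\omega1\otimes\M_{b_k}.
\]
Here $b_k\to\infty$, because $M_2$ is of type II$_1$.

We now let the two dimensions grow at different speeds. Let $\omega^2$ be the ultrafilter on pairs $(k,l)$ given by $\lim_{\omega^2}=\lim_{k\to\omega}\lim_{l\to\omega}$. The embeddings of $M_1$ and $M_2$ combine to an embedding
\[
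\iota:M\to\prod_{\omega^2}\M_{a_k}\otimes\M_{b_l}.
\]
We check that $\iota$ is irreducible. The $\sigma_k\otimes\sigma_l$ are irreducible representations of $\Gamma\times\Gamma$. So by \eqref{kazhdan}, $M\overline\otimes M$ is irreducible in $\prod_{\omega^2}\M_{a_k}\otimes\M_{b_k}\otimes\M_{a_l}\otimes\M_{b_l}$. An element commuting with $\iota(M)$, placed in the first and fourth legs, commutes with $M\overline\otimes M$ and is therefore a scalar.

By Theorem \ref{lifting}, $\iota$ is given on $\Gamma$ by representations $\rho_{k,l}\in\Irr(\Gamma)$ with $\lim_{\omega^2}\dim\rho_{k,l}/a_kb_l=1$. As $b_l\to\infty$, we may arrange the identification of the ultraproducts so that the space of $\rho_{k,l}$ is $\C^{a_k}\otimes\C^{b_{k,l}}$ plus a summand of negligible dimension, and so that
\[
\iota(M_1)\subset\prod_{\omega^2}D_{k,l},\qquad D_{k,l}=(\M_{a_k}\otimes1)\oplus\C.
\]
For almost all $k$ we have $\lim_l\dim\rho_{k,l}=\infty$. Lemma \ref{reps}(2) then gives an embedding $\rho^k:M\to\prod_{l\to\omega}\mathrm{End}(\rho_{k,l})$. The subalgebra $D_k=\prod_{l\to\omega}D_{k,l}$ is finite dimensional. We have $\iota(x)=(\rho^k(x))_k$ for $x\in\C\Gamma$, hence for all $x\in M$. So the $\|\cdot\|_2$-distance from $\rho^k(x)$ to $D_k$ tends to $0$ for every $x\in M_1$.

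It follows that the unital trace preserving completely positive maps
\[
\Phi_k=(\rho^k)^{-1}\circ E_{\rho^k(M_1)}\circ E_{D_k}\circ\rho^k:M_1\to M_1
\]
converge to the identity pointwise. By property (T) they converge uniformly on the unit ball. This is impossible: if $u_j\in\U(M_1)$ tends weakly to $0$, then $\lim_j\|\Phi_k(u_j)\|_2=0$ for each $k$.
\end{proof}

\section{Property (T) and matrix approximations}\label{approx}
In this section we prove Theorem \ref{lifting}. The aim is to extend $\pi$ from elementary matrices over $\Z$ to elementary matrices over a ring $R=\prod_\omega\Z/q_k$. Claims \ref{angle} and \ref{correct} give a self-correction procedure. We use it in Claims \ref{irrlift} and \ref{genlift} to construct the extension along one row. Claim \ref{unique} shows that such extensions are unique, and from this we obtain the Steinberg relations in Claim \ref{steinberg}. It then remains to average over the finite groups $\SL_n(\Z/q_k)$.

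Let $N=n-4$ and $L=\SL_N(\Z)$, and let $b_1,\dots,b_N$ be the standard basis of $\Z^N$. A \emph{frame} is a proper subset of a basis of $\Z^N$. The group $L$ acts transitively on ordered frames of each size. For a frame $X$, let $L_X$ be its pointwise stabilizer. In a unitary representation of $L$, let $E_X$ be the projection onto the $L_X$-invariant vectors.

\begin{claim}\label{angle}
If $N$ is large enough, the following holds with $\eta=1/100$ in every unitary representation of $L$. If $X\sqcup Y\sqcup Z$ is a frame, $|X|\le1$ and $|Y|,|Z|\le2$, then $\|E_{X\cup Z}E_{X\cup Y}-E_X\|\le\eta$.
\end{claim}
\begin{proof}
We may assume the frame consists of standard basis vectors. Let $\xi$ be a unit vector in the range of $E_{X\cup Y}-E_X$. Choose $r\ge(N-4)/2$ disjoint sets $Y_1,\dots,Y_r$ of basis vectors outside $X\cup Z$, each of size $|Y|$. Choose $g_i\in L_{X\cup Z}$ mapping $Y$ onto $Y_i$ up to signs, and put $\bar\xi=\frac1r\sum_ig_i\xi$. Then $E_{X\cup Z}\xi=E_{X\cup Z}\bar\xi$ and $E_X\bar\xi=0$.

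An elementary matrix in $L_X$ moves only one basis vector. So it fixes all but at most one of the $g_i\xi$, and it moves $\bar\xi$ by at most $2/r$. Let $L'\subset L_X$ be the special linear group on the basis vectors outside $X$. By \eqref{kassabov}, every element of $L'$ moves $\bar\xi$ by $O(N^{-1/2})$.

If $X=\emptyset$ then $L_X=L'$. Otherwise $L_X=\Z^{N-1}\rtimes L'$. Every vector of $\Z^{N-1}$ is a sum of two primitive vectors, and these are $L'$-conjugate to an elementary matrix. In both cases every element of $L_X$ moves $\bar\xi$ by $O(N^{-1/2})$. Therefore $\|\bar\xi\|=\|\bar\xi-E_X\bar\xi\|=O(N^{-1/2})$.
\end{proof}

Let $L$ act on an abelian tracial von Neumann algebra $(\V,\tau)$ by an ergodic trace preserving action. The $E_X$ are then conditional expectations, and $E_\emptyset=\tau$. If $u\in\U(\V)$ is fixed by $L_{b_1}$, put $u_v=g\cdot u$ for primitive $v=gb_1$. For a frame $\{v,w\}$ put
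\[
c(v,w)=u_{v+w}u_v^*u_w^*,\qquad\mathrm{def}(u)=\|c(v,w)-1\|_2.
\]
The number $\mathrm{def}(u)$ does not depend on the frame. Let $W$ be the group of all such $u$ with $\mathrm{def}(u)=0$. For $u\in W$, the homomorphism $\Z^N\to\U(\V)$ sending $b_i$ to $u_{b_i}$ is equivariant for the elementary matrices, hence for $L$.

\begin{claim}\label{correct}
There is $c_0>0$ such that distinct elements of $W$ are at distance at least $c_0$ in $\|\cdot\|_2$. If $u\in\U(\V)$ is fixed by $L_{b_1}$ and $\mathrm{def}(u)\le1/32$, then $u$ is within $4\,\mathrm{def}(u)$ of $W$.
\end{claim}
\begin{proof}
Each $u\in W$ defines a representation of $\Z^N\rtimes L$ on $L^2(\V)$, in which $b_i$ acts as multiplication by $u_{b_i}$. If $\|u-1\|_2$ is small, the vector $1$ is almost invariant, so there is a non-zero invariant vector. By ergodicity this vector is a scalar, and thus $u=1$. This proves the first assertion.

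For the second, let $\varepsilon=\mathrm{def}(u)$. For a frame $\{v,z\}$ put
\[
x(v,z)=u_{v+z}u_z^*=c(v,z)u_v,\qquad a_v=E_v(x(v,z)).
\]
Then $a_v$ does not depend on $z$, $g\cdot a_v=a_{gv}$, and $\|a_v-u_v\|_2\le\varepsilon$. Applying Claim \ref{angle} to $x(v,z)-u_v$ gives
\begin{equation}\label{indep}
\|E_{v,w}(x(v,z))-a_v\|_2\le\eta\varepsilon\quad\text{for every frame }\{v,w,z\}.
\end{equation}

We first show that $a_v$ is almost unitary. Let $\{v,z,z'\}$ be a frame, $x=x(v,z)$ and $x'=x(v,z')$. By \eqref{indep}, $E_v(xx'^*)=E_v(E_{v,z'}(x)x'^*)$ is within $\eta\varepsilon$ of $|a_v|^2$. Also $xx'^*=c_1c_2^*$, where $c_1=c(v+z',z-z')$ and $c_2=c(z',z-z')$. Hence
\[
0\le1-\mathrm{Re}(xx'^*)=\tfrac12|c_1-c_2|^2\le|c_1-1|^2+|c_2-1|^2.
\]
The element $|c_i-1|^2$ has trace $\varepsilon^2$ and $\|\cdot\|_2$-norm at most $2\varepsilon$. The two arguments of $c_i$ form a frame together with $v$. So Claim \ref{angle} with $X=\emptyset$ gives $\|E_v(|c_i-1|^2)\|_2\le\varepsilon^2+2\eta\varepsilon$. Therefore
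\[
\mu:=\|1-|a_v|^2\|_2\le2\varepsilon^2+5\eta\varepsilon.
\]

Next, for a frame $\{v,w,z\}$ we have $x(v+w,z)=x(v,w+z)\,x(w,z)$. We apply $E=E_{v,w}$ to this identity. For unitaries $y,y'\in\V$, the conditional Cauchy--Schwarz inequality gives
\[
|E(yy')-E(y)E(y')|\le\tfrac12(1-|E(y)|^2)+\tfrac12(1-|E(y')|^2).
\]
Using \eqref{indep} for each of the three terms, we obtain $\|a_{v+w}-a_va_w\|_2\le\mu+5\eta\varepsilon$.

Let $u'$ be an $L_{b_1}$-fixed unitary with $a_{b_1}=u'|a_{b_1}|$. Then $\|u'-a_{b_1}\|_2\le\mu$, so
\[
\|u'-u\|_2\le\varepsilon+\mu\le2\varepsilon,\qquad\mathrm{def}(u')\le4\mu+5\eta\varepsilon\le8\varepsilon^2+25\eta\varepsilon\le\varepsilon/2.
\]
Iterating gives a Cauchy sequence whose limit lies in $W$, within $4\varepsilon$ of $u$.
\end{proof}

For $A\subset\{1,\dots,n\}$, let $\SL_A\subset\SL_n(\Z)$ be the special linear group on the coordinates in $A$. Let $R=\prod_\omega\Z/q_k$. For $i\notin A$ we identify $R^A$ with the group of matrices $\prod_{a\in A}e_{ia}(r_a)$, on which $\SL_A$ acts by conjugation. Up to the transpose inverse automorphism, this is the standard action. Given a homomorphism $\pi$ into $\U(Q)$, an \emph{$R$-lift} of $(i,A)$ is an internal homomorphism $\rho:R^A\to\U(Q)$ such that
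\[
\rho(e_{ia})=\pi(e_{ia})\quad(a\in A),\qquad\pi(g)\rho(v)\pi(g)^*=\rho(g\cdot v)\quad(g\in\SL_A,\ v\in R^A).
\]

Let $J=\{2,3,4\}$ and $A_0=\{5,\dots,n\}$. We identify $L$ with $\SL_{A_0}$ and $b_1,\dots,b_N$ with the $e_{1a}$, $a\in A_0$. Put
\[
K=\langle\SL_J,\ e_{1j},\ e_{ja}:j\in J,\ a\in A_0\rangle,\qquad P=K\rtimes\SL_{A_0}.
\]
The elements $e_{1a}(m)=[e_{1j}(m),e_{ja}]$ are central in $K$. The group $K$ is boundedly generated by $N+1$ copies of $\Z^3\rtimes\SL_3(\Z)$. So $K$ has property (T), and hence so does $P$.

\begin{claim}\label{irrlift}
If $\pi:P\to\U(Q)$ is irreducible, then $(1,A_0)$ has an $R$-lift for some $R$.
\end{claim}
\begin{proof}
Let $\V$ be the center of $\pi(K)'\cap Q$. By Theorem \ref{ALT}, $\V=\prod_\omega\V_k$ for abelian algebras $\V_k$. The group $L$ acts on $\V$ by conjugation, and the action is ergodic because $\pi$ is irreducible. We have $\pi(b_i)\in\V$ for all $i$, and $\pi(b_1)\in W$.

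Let $S_1$ be a finite generating set of $L_{b_1}$. Fix $g,h\in L$ with $gb_1=b_2$ and $hb_1=b_1+b_2$. For $u\in\U(\V)$ put
\[
\Delta(u)=\sum_{s\in S_1}\|s\cdot u-u\|_2+\|h\cdot u-u\,(g\cdot u)\|_2,
\]
so that $W=\{\Delta=0\}$. Since $L_{b_1}$ has property (T), the unitary part of $E_{b_1}(u)$ is within $O(\Delta(u))$ of $u$. By Claim \ref{correct} there is then $\delta>0$ such that $\Delta(u)\le\delta$ implies $\mathrm{dist}(u,W)\le c_0/10$.

Define $\Delta_k$ on $\U(\V_k)$ by the same formula, using unitary representatives of $\pi(s)$, $\pi(g)$ and $\pi(h)$. Let $W_k(\varepsilon)=\{\Delta_k\le\varepsilon\}$. For fixed $\varepsilon>0$ and almost all $k$, every element of $W_k(\delta)$ is within $c_0/5$ of $W_k(\varepsilon)$. Choose $\varepsilon_k\to0$ so slowly that this remains true for $W_k=W_k(\varepsilon_k)$, and that $W_k$ contains $1$ and a representative $w_k$ of $\pi(b_1)$.

Every sequence in $\prod_kW_k$ represents an element of the $c_0$-separated group $W$. So for almost all $k$ the following hold. Two elements of $W_k$ are at distance less than $c_0/10$ or more than $9c_0/10$. The first alternative is thus an equivalence relation, and its set of classes $G_k$ is finite by compactness. The product of two elements of $W_k$ lies in $W_k(\delta)$, so it is within $c_0/5$ of a unique class. This defines a multiplication on $G_k$.

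Choosing representatives gives an injective multiplicative internal map $\prod_\omega G_k\to W$. It follows that almost every $G_k$ is a finite cancellative commutative monoid, that is, a finite abelian group. Let $q_k$ be the order of the class of $w_k$. We obtain an internal homomorphism $R\to W$, $r\mapsto u(r)$, with $u(1)=\pi(b_1)$. The map $\rho(\sum_ir_ib_i)=\prod_iu(r_i)_{b_i}$ is the required lift.
\end{proof}

\begin{claim}\label{genlift}
For every homomorphism $\pi:P\to\U(Q)$, the pair $(1,A_0)$ has an $R$-lift for some $R$.
\end{claim}
\begin{proof}
Let $S$ be a finite generating set of $P$ containing the $b_i$ and the elementary matrices of $L$. Let $\kappa$ be as in \eqref{kazhdan}. For $\alpha:S\to\U(\M_d)$, let $\ell(\alpha)\le2$ be the infimum, over $q\ge1$ and maps $\rho:(\Z/q)^N\to\U(\M_d)$, of the largest of the numbers
\[
\|\rho(v+w)-\rho(v)\rho(w)\|_2,\qquad\|\alpha(s)\rho(v)\alpha(s)^*-\rho(s\cdot v)\|_2,\qquad\|\rho(b_i)-\alpha(b_i)\|_2.
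\]
Here $v,w$ and $i$ are arbitrary and $s\in S\cap L$. If the $\alpha_k$ represent $\pi|_S$, then a lift exists if and only if $\ell(\alpha_k)\to0$. Put also
\[
\gamma(\alpha)=\max_{\|x\|\le1}\Big(\|x-\tr(x)\|_2^2-\kappa\sum_{s\in S}\|[\alpha(s),x]\|_2^2\Big)+\sum_m2^{-m}\|w_m(\alpha)-1\|_2^2,
\]
where $(w_m)$ lists the relators of $P$. Both terms are non-negative. A sequence with $\gamma(\alpha_k)\to0$ defines an irreducible homomorphism of $P$, so it satisfies $\ell(\alpha_k)\to0$ by Claim \ref{irrlift}.

By Theorem \ref{ALT}, $\pi(P)'\cap Q=\prod_\omega B_k$. So we can choose the $\alpha_k$ with values in $B_k'$. Write $B_k'$ as a direct sum of matrix algebras, with trace weights $\lambda_{k,j}$, and let $\alpha_{k,j}$ be the components of $\alpha_k$. Taking a common multiple of the moduli $q$ gives
\[
\ell(\alpha_k)^2\le\sum_j\lambda_{k,j}\ell(\alpha_{k,j})^2.
\]

Let $x_{k,j}$ attain the maximum in $\gamma(\alpha_{k,j})$, and let $x=(\bigoplus_jx_{k,j})_k$. The projection of $x$ onto $\pi(P)'\cap Q$ is $(\bigoplus_j\tr(x_{k,j}))_k$. So \eqref{kazhdan} and the relations of $P$ give $\sum_j\lambda_{k,j}\gamma(\alpha_{k,j})\to0$.

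If $\lim\ell(\alpha_k)>0$, then the components on which $\ell$ exceeds some fixed positive number have total weight bounded below. Among them we can choose $j_k$ with $\gamma(\alpha_{k,j_k})\to0$. This contradicts the first paragraph.
\end{proof}

\begin{claim}\label{unique}
Let $|A|\ge2$ and let $\pi:\SL_A\to\U(Q)$ be a homomorphism. If two internal $\SL_A$-equivariant homomorphisms $\rho,\rho':R^A\to\U(Q)$ agree on $\Z^A$, then they are equal.
\end{claim}
\begin{proof}
We may assume $|A|=2$. Put $f(v)=\rho(v)\rho'(v)^*$. Since $f(v+w)=\rho(v)f(w)\rho'(v)^*$, we have
\begin{equation}\label{translate}
\|f(v+w)-f(v)\|_2=\|f(w)-1\|_2\quad\text{for all }v,w\in R^2.
\end{equation}
Let $F\subset\SL_2(\Z)$ be a free subgroup of finite index, and lift $\pi|_F$ to homomorphisms $\pi_k:F\to\U(\M_{d_k})$. The group $\Z^2\rtimes F$ acts unitarily on the functions $(\Z/q_k)^2\to L^2(\M_{d_k})$, with normalized counting measure, by
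\[
(w\cdot\xi)(v)=\xi(v-w),\qquad(g\cdot\xi)(v)=\pi_k(g)\xi(g^{-1}\cdot v)\pi_k(g)^*.
\]
By equivariance and \eqref{translate}, the unit vectors $f_k=\rho_k\rho_k'^*$ are almost invariant. By relative property (T), $\sup_{w\in\Z^2}\|w\cdot f_k-f_k\|\to0$. For $w=(w_k)_k\in R^2$, \eqref{translate} now gives $\|f(w)-1\|_2=\lim\|w_k\cdot f_k-f_k\|=0$.
\end{proof}

Recall that the \emph{Steinberg group} $\St_n(R)$ is generated by elements $x_{ij}(r)$, additive in $r\in R$, subject to
\[
[x_{ij}(r),x_{hl}(s)]=1\quad(j\ne h,\ i\ne l),\qquad[x_{ij}(r),x_{jl}(s)]=x_{il}(rs)\quad(i\ne l).
\]
Our convention is $[g,g']=gg'g^{-1}g'^{-1}$.

\begin{claim}\label{steinberg}
Let $\pi:\SL_n(\Z)\to\U(Q)$ be a homomorphism. For some $R$ there are internal homomorphisms $y_{ij}:R\to\U(Q)$ which satisfy the Steinberg relations and $y_{ij}(1)=\pi(e_{ij})$.
\end{claim}
\begin{proof}
Apply Claim \ref{genlift} to $\pi|_P$. Conjugating by signed permutation matrices and restricting, we get $R$-lifts $\rho_{i,A}$ of all pairs $(i,A)$ with $2\le|A|\le N$, for the same $R$. They are unique by Claim \ref{unique}. So $y_{ij}(r)=\rho_{i,A}(e_{ij}(r))$ does not depend on the set $A\ni j$, with $2\le|A|\le3$ say. Uniqueness also gives:

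$(*)$ A unitary which commutes with $\pi(\SL_A)$ and with all $\pi(e_{ia})$, $a\in A$, commutes with the range of $\rho_{i,A}$.

Equivariance of $\rho_{i,\{j,l\}}$ shows that for distinct $i,j,l$,
\begin{equation}\label{row}
[y_{ij}(r),\pi(e_{jl})]=y_{il}(r),\qquad[y_{ij}(r),\pi(e_{lj})]=1.
\end{equation}
Below, $a$ denotes an index different from all the others.

Let $j\ne h$ and $i\ne l$. We first check that $\pi(e_{hl})$ commutes with $y_{ij}(r)$. If $l\ne j$, this is $(*)$ with $A=\{j,a\}$. If $l=j$, it follows from \eqref{row} when $h\ne i$, and it is clear when $h=i$.

Next we check that $y_{hl}(s)$ commutes with $y_{ij}(r)$. If $l\ne j$, the previous paragraph shows that $y_{hl}(s)$ commutes with $\pi(e_{ja})$, $\pi(e_{aj})$, $\pi(e_{ij})$ and $\pi(e_{ia})$, so $(*)$ applies. If $l=j$, write $y_{hj}(s)=[y_{ha}(s),\pi(e_{aj})]$. Both entries of this commutator commute with $y_{ij}(r)$.

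Finally let $i,j,l$ be distinct, $A=\{l,a\}$ and $r\in R$. By the commutation relations just proved, the maps
\[
v\mapsto y_{ij}(r)\rho_{j,A}(v)y_{ij}(r)^*\qquad\text{and}\qquad v\mapsto\rho_{i,A}(rv)\rho_{j,A}(v)
\]
are internal $\SL_A$-equivariant homomorphisms on $R^A$. They agree on $\Z^A$ by \eqref{row}, so they are equal by Claim \ref{unique}. This gives $[y_{ij}(r),y_{jl}(s)]=y_{il}(rs)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lifting}]
View $\pi$ as a homomorphism of $\SL_n(\Z)$, and let $\varphi:\St_n(R)\to\U(Q)$ be given by Claim \ref{steinberg}. The kernel of $\St_n(R)\to\SL_n(R)$ is central, since $R$ is commutative and $n\ge4$ (\cite{vdK77}). As $\pi$ is irreducible, $\varphi$ maps this kernel into the scalars $\T$.

Let $G_k=\SL_n(\Z/q_k)$. By Gaussian elimination, every element of $G_k$ is a product of a number of elementary matrices bounded in terms of $n$. Fix one such expression for each $g\in G_k$, and let $\alpha_k(g)$ be the corresponding product of representatives of the $y_{ij}$. The resulting internal map $\alpha:\SL_n(R)\to\U(Q)$ is multiplicative modulo $\T$, and $\alpha(e_{ij})\in\T\pi(e_{ij})$. So there are $c_k:G_k^2\to\T$ with
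\[
\varepsilon_k=\max_{g,h}\|\alpha_k(g)\alpha_k(h)-c_k(g,h)\alpha_k(gh)\|_2\to0.
\]

We may assume that $c_k$ is a $2$-cocycle. Indeed, by associativity its coboundary is $\exp(i\beta_k)$, where $\beta_k$ is real valued and $\|\beta_k\|_\infty\to0$. The coboundary of $\beta_k$ is small and has values in $2\pi\Z$, so it vanishes. Averaging over $G_k$ writes $\beta_k$ as the coboundary of some $\beta'_k$ with $\|\beta'_k\|_\infty\le\|\beta_k\|_\infty$. We replace $c_k$ by $c_k\exp(-i\beta_k')$.

We now follow \cite{GH17}. On $\ell^2(G_k;\C^{d_k})$ define the projective representation $(\lambda_k(g)f)(h)=c_k(h,g)f(hg)$. Let $T_k$ be the isometry from $\C^{d_k}$ given by $(T_k\xi)(h)=|G_k|^{-1/2}\alpha_k(h)\xi$. Then
\[
\|\lambda_k(g)T_k-T_k\alpha_k(g)\|_{\HS}\le\varepsilon_k\sqrt{d_k}\quad\text{for all }g\in G_k.
\]
So the average of the conjugates of $p_k=T_kT_k^*$ under $\lambda_k$ is within $2\varepsilon_k\sqrt{d_k}$ of $p_k$ in $\|\cdot\|_{\HS}$. Its spectral projection $p_k'$ for $[1/2,1]$ commutes with $\lambda_k$ and satisfies $\|p_k'-p_k\|_{\HS}\le4\varepsilon_k\sqrt{d_k}$. Thus the restriction of $\lambda_k$ to the range of $p_k'$ is a projective representation of dimension $(1+o(1))d_k$. After identifying the ultraproducts by means of $p_k'T_k$, these restrictions represent $\pi$ modulo $\T$.

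For $n\ge5$, the group $\St_n(\Z)$ is perfect, its central extensions split, and it is a central extension of $\SL_n(\Z)$ by $\Z/2$ (\cite[\S\S5, 10]{Mi71}). So our projective representations lift to unitary representations $\sigma_k$ of $\St_n(\Z)$. Since this group has no non-trivial characters, $(\sigma_k)_k$ equals the pullback of $\pi$.

Because $\pi$ is irreducible, $\sigma_k$ has an irreducible summand whose relative dimension tends to $1$. Otherwise the $\sigma_k$ would have invariant projections with traces bounded away from $0$ and $1$. Replace $\sigma_k$ by this summand. The kernel of $\St_n(\Z)\to\PSL_n(\Z)$ is finite, and it is central since $\St_n(\Z)$ is perfect. It acts in $\sigma_k$ by roots of unity of bounded order which tend to $1$. So almost every $\sigma_k$ factors through $\PSL_n(\Z)$.
\end{proof}

\section{Representation growth}\label{count}
In this section we prove Theorem \ref{growth}. Put $s=19/20$. From now on $C$ denotes constants depending only on $n$, and $[x,y]=xy-yx$.

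The orbit method reduces the problem to counting matrices over $\Z/p^K$ according to the size of their centralizers. We do this one $p$-adic digit at a time, following the reductions of the centralizers modulo $p$ (the \emph{shadows} of \cite{AKOV16}). The count at each step is controlled by an inequality for matrix algebras. Let
\[
H(a)=\min\Big\{\Big(\frac8{17}+\frac6n\Big)a,\ \frac{9a^2}{n^2}\Big\}.
\]
What matters is that $8/17<s/2$.

\begin{claim}\label{algebra}
Let $B$ be a unital subalgebra of the $n\times n$ matrices over an algebraically closed field, of codimension $a\ge n$. Let $[B,B]$ be the linear span of its commutators. Then $\dim B/[B,B]\le H(a)$.
\end{claim}
\begin{proof}
The unital subalgebras $B'$ with $\dim B'=\dim B$ and $\dim[B',B']\le\dim[B,B]$ form a closed conjugation invariant subvariety of a Grassmannian. By Borel's fixed point theorem, we may assume that $B$ is normalized by the diagonal torus. Then $B$ is spanned by diagonal matrices and matrix units $E_{ij}$.

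Write $i\to j$ if $i\ne j$ and $E_{ij}\in B$. Call $i$ and $j$ equivalent if $i=j$ or $i\to j\to i$. Let $r$ be the number of classes, and let $t\le r$ be the number of singleton classes. An arrow $i\to j$ between singletons is \emph{short} if there is no $l$ with $i\to l\to j$. Let $e$ be the number of short arrows, and $w$ the largest number of them leaving one vertex.

If $i$ is not a singleton then $E_{ii}\in B$. It follows that $[B,B]$ contains $E_{ij}$ for every arrow which is not short. It also contains $E_{ii}-E_{jj}$ for equivalent $i,j$. Hence $\dim B/[B,B]\le r+e$.

Each unordered pair of inequivalent indices contributes at least one missing matrix unit to $a$. So $a\ge n(r-1)/2$, and $r\le3a/n$. The short arrows form a graph without triangles, so $e\le t^2/4$ by Mantel's theorem. This gives $r+e\le9a^2/n^2$.

There is no arrow between the endpoints of two short arrows leaving the same vertex. Such a pair of endpoints contributes two missing matrix units. Therefore
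\[
a\ge\binom t2+\binom w2\ge\frac{t^2+w^2}2-t.
\]
Considering $w\ge t/4$ and $w\le t/4$ separately, we get
\[
e\le\min\{t^2/4,\,tw\}\le\tfrac4{17}(t^2+w^2)\le\tfrac8{17}(a+t).
\]
Thus $r+e\le\frac8{17}a+2r\le(\frac8{17}+\frac6n)a$.
\end{proof}

Let $\Xi_K$ be the set of $\xi\in M_n(\Z/p^K)$ which are not scalar modulo $p$. Let $N(\xi)$ be the index of the centralizer of $\xi$ in the ring $M_n(\Z/p^K)$. At least a quarter of the elements of this ring are invertible. So the $\GL_n(\Z_p)$-orbit of $\xi$ has at least $N(\xi)/4$ elements.

\begin{claim}\label{digits}
For all $p$ and $K\ge1$,
\[
\sum_{\xi\in\Xi_K}N(\xi)^{-1-s/2}\le C\sum_{a_1,\dots,a_K\ge2n-2}p^{\sum_i(H(a_i)-sa_i/2)}.
\]
\end{claim}
\begin{proof}
Let $Z_i$ be the centralizer of $\xi$ in $M_n(\Z/p^i)$. Let $A_i$ be its image in $M_n(\F_p)$, and $a_i$ the codimension of $A_i$. Put $A_0=M_n(\F_p)$. The $A_i$ decrease, and $a_1\ge2n-2$ since $\xi$ is not scalar modulo $p$. The kernel of $Z_i\to A_i$ is isomorphic to $Z_{i-1}$, so $N(\xi)=p^{a_1+\dots+a_K}$. It suffices to show that at most $Cp^{\sum_i(a_i+H(a_i))}$ matrices have a given sequence $(a_i)$.

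Fix $\xi$ modulo $p^i$ and a representative in $M_n(\Z_p)$. Consider its lifts $\xi+p^i\eta$ modulo $p^{i+1}$, where $\eta\in M_n(\F_p)$. For $x,y\in M_n(\Z_p)$ commuting with $\xi$ modulo $p^i$, put
\[
\omega_\eta(x,y)=p^{-i}\Tr\big((\xi+p^i\eta)[x,y]\big)\bmod p.
\]
Since $\Tr(\xi[x,y])=\Tr([\xi,x]y)$, this is a well defined alternating form on $A_i$, and its radical contains $A_{i+1}$. For $i=0$ the radical equals $A_1$. The formula $\omega_\eta=\omega_0+\Tr(\eta[\cdot,\cdot])$ makes sense for $\eta\in M_n(\overline{\F}_p)$. The identity
\begin{equation}\label{cyclic}
\omega_\eta(xy,z)=\omega_\eta(x,yz)+\omega_\eta(y,zx)
\end{equation}
shows that the radical $B$ of $\omega_\eta$ is a unital subalgebra.

Consider the locally closed set of $\eta\in M_n(\overline{\F}_p)$ for which $B$ has a given codimension $b\ge n$ in $M_n(\overline{\F}_p)$. It is defined by a rank condition on $\omega_\eta$. So a tangent vector $\eta'$ at $\eta$ satisfies $\Tr(\eta'[x,y])=0$ for all $x,y\in B$. By Claim \ref{algebra}, this set has dimension at most $b+H(b)$. It is defined by boundedly many polynomials of bounded degree, so by B\'ezout's theorem it has at most $Cp^{b+H(b)}$ points over $\F_p$.

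For the lifts with a given value of $a_{i+1}$ we have $2n-2\le b\le a_{i+1}$. As $H$ is increasing, there are at most $Cp^{a_{i+1}+H(a_{i+1})}$ of them. If $a_{i+1}=a_i$, the constant can be omitted: then $\omega_\eta=0$, which confines $\eta$ to one coset of the annihilator of $[A_i,A_i]$. Since $a_{i+1}>a_i$ for at most $n^2$ values of $i$, the claim follows.
\end{proof}

For large $n$ we have
\begin{equation}\label{margin}
H(a)-sa/2\le-0.003\,a\quad\text{for all }a>0.
\end{equation}

\begin{claim}\label{eachp}
If $n$ is large, then $\zeta_{\SL_n(\Z_p)}(s)<\infty$ for every prime $p$.
\end{claim}
\begin{proof}
By Frobenius reciprocity it suffices to treat the finite index subgroup $G_0=\exp\mathfrak h$ of Section \ref{orbit}(a). We have $\zeta_{G_0}(s)=\sum_{f\in\hat{\mathfrak h}}|G_0\cdot f|^{-1-s/2}$.

A non-trivial $f$ has the form $x\mapsto p^{-K-l}\Tr(\xi x)$ with $\xi\in\Xi_K$, for some $K\ge1$. Two conjugates of $\xi$ give the same $f$ only if they differ by a scalar $\lambda$ with $n\lambda=0$, and there are at most $n$ such scalars. Also, $G_0$ and the scalars generate a finite index subgroup of $\GL_n(\Z_p)$. So $|G_0\cdot f|\ge cN(\xi)$, with $c>0$ depending only on $n$ and $p$.

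By Claim \ref{digits} and \eqref{margin}, it remains to note that $\sum_{K\ge1}\big(\sum_{a\ge n}2^{-0.003a}\big)^K<\infty$ for large $n$.
\end{proof}

Passing to a finite index subgroup is too wasteful when $p$ varies. For large $p$ we instead apply Clifford theory to successive radicals, as Duflo does for algebraic Lie groups (\cite{Du82}).

\begin{claim}\label{largep}
If $n$ is large, then $\zeta_{\SL_n(\Z_p)}(s)\le1+Cp^{-2}$ for every prime $p>n^2$.
\end{claim}
\begin{proof}
We first consider the representations of $\SL_n(\F_p)$. A non-trivial one has dimension at least $p^{n-1}-1$, since $\SL_{n-1}(\F_p)$ permutes the non-trivial characters of a row subgroup transitively. By \cite[Theorem 1.1]{LS05}, $\zeta_{\SL_n(\F_p)}(t)\to1$ as $p\to\infty$, for fixed $t>2/n$. Taking $t=1/2$, we see that these representations contribute at most $1+Cp^{-2}$.

Let $\cO_0=M_n(\Z_p)$ and $G=\GL_n(\Z_p)$. Let $\mathcal I$ be the set of $\pi\in\Irr(G)$ which are trivial on the scalars $1+p\Z_p$ and non-trivial on $1+p\cO_0$. The scalars and $\SL_n(\Z_p)$ generate a subgroup of $G$ of index at most $n$, and $p\nmid n$. So each remaining $\pi_0\in\Irr(\SL_n(\Z_p))$ occurs in some $\pi\in\mathcal I$ with $\dim\pi\le n\dim\pi_0$, and each $\pi$ contains at most $n$ of them. It suffices to bound $\sum_{\pi\in\mathcal I}(\dim\pi)^{-s}$.

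For $f\in\hat\cO_0$, written additively, put $\omega_f(x,y)=f([x,y])$. This form satisfies \eqref{cyclic}. Define recursively
\[
\fu_j=\mathrm{Jac}(\cO_j),\qquad\cC_j=\{x\in\cO_j:\omega_f(x,\fu_j)=0\},\qquad\cO_{j+1}=\cC_j+\fu_j,
\]
where $\mathrm{Jac}$ is the Jacobson radical. By \eqref{cyclic}, $\cC_j$ and $\cO_{j+1}$ are subrings. They depend only on $f|_{\fu_j}$. The $\fu_j$ increase from $\fu_0=p\cO_0$ and the $\cO_j$ decrease. So the sequences become constant, with final terms $\cO,\fu,\cC$ satisfying $\cO=\cC+\fu$.

Let $\tau_j\in\Irr(1+\fu_j)$ be attached to $f|_{\fu_j}$ as in Section \ref{orbit}(b), and let $\tau$ be the last of these. The stabilizer of $f|_{\fu_j}$ in $\cO_j^\times$ is $\cC_j^\times$. Hence the stabilizer of $\tau_j$ is $(1+\fu_j)\cC_j^\times=\cO_{j+1}^\times$, and $\dim\tau=[\fu:\fu\cap\cC]^{1/2}$.

Given $\pi\in\mathcal I$, we choose $f$ step by step. Choose $f|_{\fu_0}$ so that $\tau_0$ occurs in $\pi$. By Clifford's theorem, $\pi$ is induced from some $\pi_1\in\Irr(\cO_1^\times)$ whose restriction to $1+\fu_0$ is a multiple of $\tau_0$. By the character formula, we can extend $f$ to $\fu_1$ so that $\tau_1$ occurs in $\pi_1$. Continuing, we find that $\pi$ is induced from an irreducible representation of $\cO^\times$ lying over $\tau$.

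It remains to extend $f$ from $\fu$ to $\cO_0$. For any extension, the restriction of $\omega_f$ to $\cC$ descends to the semisimple $\F_p$-algebra $\bar\cO=\cC/(\cC\cap\fu)=\cO/\fu$. By \eqref{cyclic}, $x\mapsto\omega_f(x,\cdot)$ is a derivation from $\bar\cO$ to its dual bimodule. It is inner because $\bar\cO$ is separable. So $\omega_f=\omega_{f'}$ on $\cC$, for some $f'\in\hat\cO_0$ vanishing on $\fu$. Replacing $f$ by $f-f'$, we may assume that $\cC$ lies in the radical of $\omega_f|_\cO$.

Write $f(x)=p^{-K}\Tr(\xi x)$ with $\xi\in M_n(\Z/p^K)$ non-zero modulo $p$. As $\pi\in\mathcal I$, we have $K\ge2$ and $\Tr\,\xi\equiv0\bmod p$. Hence $\xi\in\Xi_K$. The radical of $\omega_f$ has index $N(\xi)$ in $\cO_0$, and it contains the kernel of the map from $\cC$ to the dual of $\cO_0/\cO$ given by $\omega_f$. Therefore
\[
N(\xi)\le[\cO_0:\cO]^2\,[\cO:\cC]=[\cO_0:\cO]^2(\dim\tau)^2.
\]
Since $[G:\cO^\times]\ge[\cO_0:\cO]/4$, we get $\dim\pi\ge N(\xi)^{1/2}/4$.

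The matrix $\xi$ determines $\cO$ and $\tau$. The number of irreducible representations of $\cO^\times$ over the invariant representation $\tau$ is at most the number of conjugacy classes of $\bar\cO^\times$ (\cite{Ga70}). This group is a product of groups $\GL_{m_i}(\F_{p^{e_i}})$ with $\sum_im_ie_i\le n$. Since $\GL_m(\F_q)$ has at most $q^m$ classes, each $\xi$ arises from at most $p^n$ representations $\pi$. If $\xi$ arises from $\pi$, so do all its conjugates, and there are at least $N(\xi)/4$ of them. With Claim \ref{digits} we conclude that
\[
\sum_{\pi\in\mathcal I}(\dim\pi)^{-s}\le Cp^n\sum_{K\ge2}\sum_{\xi\in\Xi_K}N(\xi)^{-1-s/2}\le C\sum_{K\ge2}\ \sum_{a_1,\dots,a_K\ge2n-2}p^{\,n+\sum_i(H(a_i)-sa_i/2)}.
\]

Let $a=\sum_ia_i$, so that $a\ge4n-4$. If $a\ge1000n$, the last exponent is at most $-0.002a$ by \eqref{margin}. If $a<1000n$, then $\sum_iH(a_i)\le9a^2/n^2\le n/2$ for large $n$. The exponent is then at most $3n/2-0.475a\le-0.002a$. So the sum is at most
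\[
C\sum_{K\ge2}\Big(\sum_{b\ge n}p^{-0.002b}\Big)^K\le Cp^{-2}.\qedhere
\]
\end{proof}

By \eqref{euler}, Claims \ref{eachp} and \ref{largep} prove Theorem \ref{growth}.

\subsection{Back to the question of Connes}
The constant $n_0$ given by the proofs is effective but very large, and Theorem \ref{prime} says nothing about small $n$. We also do not prove that the factors $L(\PSL_n(\Z))$ are pairwise non-isomorphic. However, if $m,n\ge n_0$ and $L(\PSL_m(\Z))$ is stably isomorphic to $L(\PSL_n(\Z))$, then Proposition \ref{transfer} applies in both directions. So $\zeta_{\PSL_m(\Z)}$ and $\zeta_{\PSL_n(\Z)}$ have the same abscissa of convergence. Any two distinct values of this abscissa for large ranks would therefore give a further pair of non-isomorphic factors.

\begin{thebibliography}{AKOV16}
\bibitem[AA18]{AA18} A. Aizenbud, N. Avni, {\it Counting points of schemes over finite rings and counting representations of arithmetic lattices}. Duke Math. J. \textbf{167} (2018).
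\bibitem[ALT26]{ALT26} V. Alekseev, J. Liu, A. Thom, {\it Spectral gap, internality of relative commutants, and non-hyperlinear groups}. arXiv:2609.37761.
\bibitem[AP18]{AP18} C. Anantharaman, S. Popa, {\it An introduction to II$_1$ factors}. Book preprint, 2018.
\bibitem[AKOV13]{AKOV13} N. Avni, B. Klopsch, U. Onn, C. Voll, {\it Representation zeta functions of compact $p$-adic analytic groups and arithmetic groups}. Duke Math. J. \textbf{162} (2013).
\bibitem[AKOV16]{AKOV16} N. Avni, B. Klopsch, U. Onn, C. Voll, {\it Similarity classes of integral $\mathfrak p$-adic matrices and representation zeta functions of groups of type $A_2$}. Proc. Lond. Math. Soc. \textbf{112} (2016).
\bibitem[BMS67]{BMS67} H. Bass, J. Milnor, J.-P. Serre, {\it Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$}. Publ. Math. IH\'ES \textbf{33} (1967).
\bibitem[BL20]{BL20} O. Becker, A. Lubotzky, {\it Group stability and property (T)}. J. Funct. Anal. \textbf{278} (2020).
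\bibitem[Be07]{Be07} B. Bekka, {\it Operator-algebraic superrigidity for $\SL_n(\Z)$, $n\ge3$}. Invent. Math. \textbf{169} (2007).
\bibitem[BdlHV08]{BdlHV08} B. Bekka, P. de la Harpe, A. Valette, {\it Kazhdan's property (T)}. Cambridge University Press, 2008.
\bibitem[BLR93]{BLR93} M. Blum, M. Luby, R. Rubinfeld, {\it Self-testing/correcting with applications to numerical problems}. J. Comput. System Sci. \textbf{47} (1993).
\bibitem[Bu21]{Bu21} N. Budur, {\it Rational singularities, quiver moment maps, and representations of surface groups}. Int. Math. Res. Not. IMRN (2021).
\bibitem[Bu91]{Bu91} M. Burger, {\it Kazhdan constants for $\SL(3,\Z)$}. J. Reine Angew. Math. \textbf{413} (1991).
\bibitem[CDHK24]{CDHK24} I. Chifan, S. Das, C. Houdayer, K. Khan, {\it Examples of property (T) II$_1$ factors with trivial fundamental group}. Amer. J. Math. \textbf{146} (2024).
\bibitem[CIOS23]{CIOS23} I. Chifan, A. Ioana, D. Osin, B. Sun, {\it Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity}. Ann. of Math. \textbf{198} (2023).
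\bibitem[Co80a]{Co80a} A. Connes, {\it A factor of type II$_1$ with countable fundamental group}. J. Operator Theory \textbf{4} (1980).
\bibitem[Co80b]{Co80b} A. Connes, {\it Classification des facteurs}. Operator algebras and applications, Part 2 (Kingston, 1980), Proc. Sympos. Pure Math. \textbf{38}, 1982.
\bibitem[CJ85]{CJ85} A. Connes, V. Jones, {\it Property T for von Neumann algebras}. Bull. Lond. Math. Soc. \textbf{17} (1985).
\bibitem[CH89]{CH89} M. Cowling, U. Haagerup, {\it Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}. Invent. Math. \textbf{96} (1989).
\bibitem[Du82]{Du82} M. Duflo, {\it Th\'eorie de Mackey pour les groupes de Lie alg\'ebriques}. Acta Math. \textbf{149} (1982).
\bibitem[Ga70]{Ga70} P. X. Gallagher, {\it The number of conjugacy classes in a finite group}. Math. Z. \textbf{118} (1970).
\bibitem[GS09]{GS09} J. Gonz\'alez-S\'anchez, {\it Kirillov's orbit method for $p$-groups and pro-$p$ groups}. Comm. Algebra \textbf{37} (2009).
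\bibitem[GH17]{GH17} W. T. Gowers, O. Hatami, {\it Inverse and stability theorems for approximate representations of finite groups}. Sb. Math. \textbf{208} (2017).
\bibitem[Ho77]{Ho77} R. Howe, {\it Kirillov theory for compact $p$-adic groups}. Pacific J. Math. \textbf{73} (1977).
\bibitem[JZ06]{JZ06} A. Jaikin-Zapirain, {\it Zeta function of representations of compact $p$-adic analytic groups}. J. Amer. Math. Soc. \textbf{19} (2006).
\bibitem[vdK77]{vdK77} W. van der Kallen, {\it Another presentation for Steinberg groups}. Indag. Math. \textbf{39} (1977).
\bibitem[Ka05]{Ka05} M. Kassabov, {\it Kazhdan constants for $\SL_n(\Z)$}. Internat. J. Algebra Comput. \textbf{15} (2005).
\bibitem[Ka67]{Ka67} D. Kazhdan, {\it On the connection of the dual space of a group with the structure of its closed subgroups}. Funktsional. Anal. i Prilozhen. \textbf{1} (1967).
\bibitem[LL08]{LL08} M. Larsen, A. Lubotzky, {\it Representation growth of linear groups}. J. Eur. Math. Soc. \textbf{10} (2008).
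\bibitem[LS05]{LS05} M. Liebeck, A. Shalev, {\it Character degrees and random walks in finite groups of Lie type}. Proc. Lond. Math. Soc. \textbf{90} (2005).
\bibitem[Mi71]{Mi71} J. Milnor, {\it Introduction to algebraic K-theory}. Ann. of Math. Studies \textbf{72}, 1971.
\bibitem[Oz04]{Oz04} N. Ozawa, {\it Solid von Neumann algebras}. Acta Math. \textbf{192} (2004).
\bibitem[Pe26]{Pe26} J. Peterson, {\it On ultraproduct approximations and property (T) factors}. arXiv:2605.16669.
\bibitem[Po12]{Po12} S. Popa, {\it On the classification of inductive limits of II$_1$ factors with spectral gap}. Trans. Amer. Math. Soc. \textbf{364} (2012).
\bibitem[Su26]{Su26} Y. Suzuki, {\it Examples of property (T) II$_1$ factors with nontrivial fundamental groups}. arXiv:2612.11177.
\bibitem[Ta22]{Ta22} H. Tan, {\it Spectral gap characterizations of property (T) for II$_1$ factors}. arXiv:2202.06089.
\end{thebibliography}
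\end{document}
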